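\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}

\begin{document}
\title[Blow-up for the periodic critical gKdV]{Finite time blow-up for the periodic critical generalized KdV equation and applications}
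\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing quintic KdV equation on the circle. We prove that every nonzero $H^1$ datum with zero mean, nonpositive energy and mass close to that of the ground state blows up in finite time. The blow-up takes place at a point and is stable in $H^1$. As applications, we find the mass threshold for blow-up at each value of the mean, and we show that Gaussian data blow up with positive probability. On the line, the same method gives blow-up at a finite point for an open and dense set of negative energy data near the ground state mass.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The critical gKdV equation and its conservation laws}
The focusing mass critical generalized Korteweg--de Vries (gKdV) equation is
\begin{equation}\label{gKdV}
\begin{cases}
\partial_t u+\partial_x(\partial_x^2u+u^5)=0,\\
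u(0,x)=\varphi(x)\in H^1,
\end{cases}
\end{equation}
where $u$ is real valued and $x$ belongs to $\T=\R/(2\pi\Z)$ or to $\R$. The problem is locally well-posed, with an existence time that depends only on $\|\varphi\|_{H^1}$; see \cite{KPV} for the line and \cite{B,St,CKSTT} for the circle. We denote by $(T_-,T_+)$ the maximal interval of existence. Thus $\|\partial_xu(t)\|_{L^2}\to\infty$ at a finite endpoint. The flow preserves
$$
\cM(u)=\int u^2dx,\qquad \cH(u)=\frac12\int(\partial_xu)^2dx-\frac16\int u^6dx,\qquad\text{and, on $\T$,}\quad \cI(u)=\int_\T u\,dx .
$$
The ground state $Q(y)=3^{1/4}\cosh^{-1/2}(2y)$ solves $Q''+Q^5=Q$ on $\R$. It generates solitons $\la^{-1/2}Q((x-\la^{-2}t)/\la)$ of width $\la$ and speed $\la^{-2}$. Throughout, $\|\cdot\|$ is the $L^2$ norm, and norms of $Q$ are taken on $\R$, so that $\|Q\|^2=2\|Q'\|^2=\sqrt3\pi/2$. Weinstein's inequality \cite{W1} reads
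\begin{equation}\label{GN}
\cH(v)\geq\frac12\|v'\|^2\Big(1-\frac{\|v\|^4}{\|Q\|^4}\Big),\qquad v\in H^1(\R).
\end{equation}
It also holds for mean zero $v\in H^1(\T)$: cut the circle at a zero of $v$ and extend $v$ by zero.

\subsection{Blow-up on the line and the periodic problem}
On the line, solutions with mass slightly above $\|Q\|^2$ have been studied in depth. Merle \cite{Me} proved that negative energy forces blow-up in finite or infinite time. Martel--Merle \cite{MM2} showed that the time is finite when the datum decays fast enough on the right. For such data, Martel--Merle--Rapha\"el \cite{MMR1} obtained the rate $\|\partial_xu(t)\|\approx(T_+-t)^{-\nu}$ with $\nu=1$. They also constructed a blow-up solution of mass exactly $\|Q\|^2$ \cite{MMR2}, as well as solutions with any $\nu>11/13$ and solutions that blow up in infinite time \cite{MMR3}. Manatova \cite{Man} extended the range to $\nu>1/2$. In all these regimes the soliton travels an infinite distance. Martel--Pilod \cite{MP1,MP2} constructed special solutions that blow up at a finite point, first with $\nu=2/5$ and then with a continuum of rates. The compactness method of \cite{MP1} gives no information on stability.

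On the circle, a soliton that travels an infinite distance meets its own radiation infinitely often. Planchon--Tzvetkov--Visciglia \cite{PTV} singled out the extension of \cite{MMR1,MMR2,MMR3} to the periodic setting as an open problem. They also noted that most of their results on Sobolev norms and Gaussian measures carry over to focusing equations if an $H^1$ bound is assumed. We are not aware of any earlier blow-up result for \eqref{gKdV} on $\T$. We show here that blow-up does occur, under a criterion that involves only the conservation laws, and that it differs from the blow-up of \cite{MMR1,MMR2,MMR3}.

We use the following terminology. A solution is a \emph{bubble} on a time interval if
\begin{equation}\label{bubble}
u(t,x)=\frac{\sigma}{\la(t)^{1/2}}\,(Q+\ep)\Big(t,\frac{x-X(t)}{\la(t)}\Big),\qquad\sigma\in\{\pm1\},
\end{equation}
with $\ep$ small; see Definition~\ref{def} for the precise conditions. On $\T$ the formula is used for $|x-X(t)|<\pi$, and the center $X(t)$ is lifted to $\R$. The center is increasing, with $\dot X\approx\la^{-2}\approx\|\partial_xu\|^2/\|Q'\|^2$. We say that $u$ \emph{blows up at a point} at time $T_+$ if $T_+<\infty$, $u$ is a bubble near $T_+$, and $X(t)$ has a finite limit as $t\uparrow T_+$. The same definition applies at $T_-$. Finally, $\cH_+=\max(\cH,0)$.

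\subsection{Negative energy blow-up on the circle}
Our main result is the following.

\begin{theorem}\label{main}
There exists $\delta>0$ with the following property. Let $\varphi\in H^1(\T)\setminus\{0\}$ satisfy
\begin{equation}\label{hypmain}
\cI(\varphi)=0,\qquad \cH(\varphi)\leq0,\qquad \cM(\varphi)<\|Q\|^2+\delta .
\end{equation}
Then $T_-$ and $T_+$ are finite, and the solution blows up at a point at both times. It is a bubble on $(T_-,T_+)$, its center travels a total distance at most $4\pi$, and
\begin{equation}\label{18}
\int_{T_-}^{T_+}\|\partial_xu(t)\|^2dt\leq18 .
\end{equation}
Moreover, for all data in an $H^1(\T)$ neighborhood of $\varphi$, of zero mean or not, the solution blows up at a point in both time directions.
\end{theorem}

Data satisfying \eqref{hypmain} are easy to find. Since $\cH(cQ)<0$ for $c>1$, and test functions of zero integral are dense in $H^1(\R)$, there are functions
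\begin{equation}\label{g}
g\in C_c^\infty(\R),\qquad \int g=0,\qquad \cH(g)<0,\qquad \|g-Q\|_{H^1}\ \text{arbitrarily small}.
\end{equation}
For small $\ell$, the function $g_\ell=\ell^{-1/2}g(\cdot/\ell)$ fits in one period. It satisfies \eqref{hypmain}, and so do the mean zero trigonometric polynomials close to it.

Theorem~\ref{main} comes from an a priori estimate, which says that a bubble whose sign does not agree with the sign of the mean cannot go twice around the circle. We allow a background $z$, which will be used to reach large masses.

\begin{theorem}\label{laps}
There exists $\delta>0$ with the following property. Let $u$ solve \eqref{gKdV} on $[t_1,t_2]\times\T$, let $z\in H^1(\T)$, and assume that for all $t\in[t_1,t_2]$
\begin{equation}\label{hyp}
\|u(t)-z\|^2\leq\|Q\|^2+\delta,\qquad \|\partial_xu(t)\|\geq1,\qquad \cH_++\cI^6+\|z\|_{H^1}^6\leq\delta\|\partial_xu(t)\| .
\end{equation}
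Then $u$ is a bubble on $[t_1,t_2]$, and $\sigma$ is the sign of $\int u^5$. If in addition
\begin{equation}\label{sign}
\sigma\cI\leq\|\partial_xu(t_0)\|^{-3/2}\qquad\text{for some }t_0\in\{t_1,t_2\},
\end{equation}
then
$$
X(t_2)-X(t_1)<4\pi\qquad\text{and}\qquad\int_{t_1}^{t_2}\|\partial_xu(t)\|^2dt\leq18 .
$$
\end{theorem}

\begin{proof}[Proof that Theorem~\ref{laps} implies Theorem~\ref{main}]
By \eqref{GN} we have $\|\varphi\|\geq\|Q\|>1$. Poincar\'e's inequality gives $\|\partial_xu(t)\|^2\geq\cM-\cI^2/(2\pi)$ for any solution. Hence \eqref{hyp} holds with $z=0$ on the whole lifespan, for $\varphi$ and for all data close to $\varphi$. For $\varphi$ itself, \eqref{sign} holds on every compact interval. This gives \eqref{18} and the bound on the distance. For nearby data, \eqref{sign} holds with $t_0=0$, and we get the same bounds on $(T_-,0]$ and on $[0,T_+)$ separately. Since $\|\partial_xu\|\geq1$, the lifespan is bounded. Since $X$ is monotone and bounded, it converges at both ends.
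\end{proof}

For solutions of arbitrary energy and mass below $\|Q\|^2+\delta$, condition \eqref{hyp} holds with $z=0$ as soon as $\|\partial_xu(t)\|$ is large. The same argument therefore gives a rigidity statement.

\begin{cor}\label{rigid}
Let $\varphi\in H^1(\T)$ have zero mean and $\cM(\varphi)<\|Q\|^2+\delta$. If $\|\partial_xu(t)\|\to\infty$ as $t\uparrow T_+\in(0,\infty]$, then $T_+<\infty$, $u$ blows up at a point, and $\int_0^{T_+}\|\partial_xu\|^2dt<\infty$. In particular, no rate $\nu\geq1/2$ occurs in this class.
\end{cor}

We now describe the proof of Theorem~\ref{laps}. Let $\La f=\frac12f+yf'$. We test the solution against a primitive of $\La Q$ that moves with the bubble. Functionals of this kind go back to Bona--Souganidis--Strauss \cite{BSS}, and in the critical case to Martel--Merle \cite{MM1,MM2}. There are two new points.

First, we work on the universal cover and multiply the test function by a tent function spanning two periods. The values of the functional before and after two laps are then determined by $\cI$, up to small errors. In between, the tent interacts with the bubble and with its periodic copy, and this produces a positive term.

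Second, that term is of size $\la$, which may be far smaller than the terms quadratic in $\ep$. These terms cannot be treated as errors. They form an expression that also appears in the work of Merle--Rapha\"el \cite{MR} on NLS, but under different orthogonality conditions, so the coercivity proved there does not apply. We show that it is positive \emph{on average in time}. After a Fourier transform in time, this comes down to the sign of one explicit integral. No numerical computation is needed.

\subsection{The mass threshold and Gaussian measures}
On the circle the threshold for blow-up depends on the mean.

\begin{theorem}\label{threshold}
Consider \eqref{gKdV} on $\T$.
\begin{itemize}
\item[(i)] If $\cM(\varphi)<\|Q\|^2+\cI(\varphi)^2/(2\pi)$, or if $\cM(\varphi)=\|Q\|^2$, then the solution is global and bounded in $H^1$.
\item[(ii)] If $I\in\R$ and $M>\|Q\|^2+I^2/(2\pi)$, there is $\varphi\in C^\infty(\T)$ with $\cI(\varphi)=I$ and $\cM(\varphi)=M$ such that, for all data in an $H^1$ neighborhood of $\varphi$, the solution blows up at a point at a finite time $T_+$.
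\end{itemize}
\end{theorem}

Thus the minimal mass solution of \cite{MMR2} has no periodic counterpart. Part (i) also shows that Theorem~\ref{main} needs an assumption on the mean, even for concentrated data. For small $\ell$, the function $(1+\ell^2)\ell^{-1/2}Q(x/\ell)$ leads to blow-up on $\R$ by \cite{MM2}. Its restriction to $[-\pi,\pi]$ still has negative energy. But it has mass $\|Q\|^2+O(\ell^2)$ and $\cI^2\approx\ell$, so it gives a global solution on $\T$.

As in \cite{PTV}, let $\mu_k$ be the law of $\sum_{n\neq0}g_n(1+n^2)^{-k/2}e^{inx}$, where $(g_n)_{n>0}$ are independent standard complex Gaussians and $g_{-n}=\overline{g_n}$. For $k\geq2$ this measure is carried by the mean zero subspace of $H^1(\T)$, and it charges every nonempty open subset of that subspace. Theorem~\ref{main}, \eqref{g} and Theorem~\ref{threshold}(i) give the following.

\begin{cor}
Let $k\geq2$ and $r>0$. The solution of \eqref{gKdV} on $\T$ is global for $\mu_k$-almost every $\varphi$ with $\|\varphi\|\leq r$ if and only if $r\leq\|Q\|$.
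\end{cor}

In particular, the global quasi-invariance theorem of \cite{PTV} cannot be extended to the focusing quintic equation without a restriction on the data.

\subsection{Generic blow-up on the line}
Our estimate also applies on $\R$, where it settles the alternative in Merle's theorem for generic data.

\begin{theorem}\label{line}
There exists $\delta>0$ such that the open set
$$
\mathcal U=\{\varphi\in H^1(\R):\ \cH(\varphi)<0,\ \cM(\varphi)<\|Q\|^2+\delta\}
$$
has an open and dense subset on which $T_+<\infty$, the solution blows up at a finite point, and $\int_0^{T_+}\|\partial_xu\|^2dt<\infty$.
\end{theorem}

The rate $\nu=1$ is stable among data that decay on the right \cite{MMR1}. By Theorem~\ref{line}, the data in $\mathcal U$ with this rate are nowhere dense in the energy space.

\subsection{An informal conclusion}
The following heuristic, suggested by the formal computations in \cite{MMR3,MP1}, is not used in the proofs. A bubble reverses the sign of the long waves that it overtakes. If a positive bubble has width $\la_0$ before a lap and $\la_1$ after it, and the radiation initially has integral $r$, then
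$$
\cI=\la_0^{1/2}\int Q+r=\la_1^{1/2}\int Q-r .
$$
This is impossible when $\cI\leq0$, so the bubble must collapse on the way.

We do not determine the exact blow-up rate, nor do we describe all bubbles with $\sigma\cI>0$. The borderline case $\cM=\|Q\|^2+\cI^2/(2\pi)$ with $\cI\neq0$ is also left open.

\subsection{Organization of the paper}
Section~\ref{mod} contains the modulation estimates. Theorems~\ref{laps}, \ref{threshold} and \ref{line} are proved in Sections~\ref{functional}, \ref{secthreshold} and \ref{secline} respectively. The spectral inequality used in Section~\ref{functional} is proved in the Appendix.

\section{Modulation estimates}\label{mod}

We treat $\T$ and $\R$ together, and regard functions on $\T$ as periodic functions on $\R$. We write $(f,g)=\int_\R fg$. The constants in $\lesssim$ and $O(\cdot)$ are absolute. In particular they do not depend on the parameter $\eta>0$ below, which is fixed small enough at the end; $\delta$ is then chosen in terms of $\eta$.

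Let $\cL=-\partial_y^2+1-5Q^4$ and $m=\frac14\int Q$. Direct computations give $\cH(Q)=0$ and
\begin{equation}\label{ids}
\begin{gathered}
\cL Q'=0,\qquad \cL\La Q=-2Q,\qquad \int\La Q=-2m,\qquad\int Q^5=4m,\\
(Q,\La Q)=0,\qquad (Q',y\La Q)=\|\La Q\|^2 .
\end{gathered}
\end{equation}
We quote two classical facts.
\begin{itemize}
\item[(V)] If $v_n\in H^1(\R)$ satisfy $\|v_n'\|\to\|Q'\|$, $\limsup\|v_n\|\leq\|Q\|$ and $\limsup\cH(v_n)\leq0$, then up to a subsequence, a sign and translations, $v_n\to Q$ in $H^1(\R)$. See \cite{W2,Me}.
\item[(C)] There is $c\in(0,1)$ such that, for all $f\in H^1(\R)$,
$$
(\cL f,f)\geq c\|f\|_{H^1}^2-c^{-1}\big((f,Q)^2+(f,\La Q)^2+(f,y\La Q)^2\big).
$$
See \cite[Lemma~2.1]{MMR1}.
\end{itemize}

Given $\la>0$, we set
$$
D=(-\pi/\la,\pi/\la),\quad\kappa=\la\quad\text{on the circle},\qquad\qquad D=\R,\quad\kappa=0\quad\text{on the line}.
$$

\begin{definition}\label{def}
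A solution $u$ is a \emph{bubble} on an interval if there are $\sigma\in\{\pm1\}$ and $C^1$ functions $\la>0$ and $X$ on that interval such that
$$
w(t,y)=\sigma\la^{1/2}u(t,X+\la y)\quad(y\in\R),\qquad \ep=w-Q\quad(y\in D)
$$
satisfy
\begin{gather}
(w,\La Q)=(w,y\La Q)=0,\label{orth}\\
\kappa+\|\ep_y\|_{L^2(D)}+\|\ep\|_{L^5(D)}\leq\eta,\label{small}\\
\int_D\ep^6\leq\eta\Big(\int_D\ep_y^2+\kappa\Big),\qquad\la^2\cH\leq\eta\kappa.\label{small2}
\end{gather}
\end{definition}

\begin{proposition}\label{decomp}
For every small $\eta>0$ there is $\delta>0$ such that the following holds.
\begin{itemize}
\item On $\T$, a solution is a bubble on any interval where \eqref{hyp} holds. If $z=0$, then also $\|\ep\|_{H^1(D)}\leq\eta$.
\item On $\R$, a solution with datum in $\mathcal U$ is a bubble on $(T_-,T_+)$, and $\sigma$ and $X(0)$ depend continuously on the datum.
\end{itemize}
\end{proposition}

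\begin{proof}
We give the proof on the circle. On the line one applies (V) directly and then argues in the same way. Below, $o(1)$ refers to $\delta\to0$.

Let $u_n,z_n\in H^1(\T)$ satisfy \eqref{hyp} with $\delta=\delta_n\to0$, and set $\ell_n=\|Q'\|/\|u_n'\|$. Write $u_n-z_n=v_n+c_n$, where $c_n$ is constant and $v_n$ has zero mean. By \eqref{hyp},
$$
\|u_n-v_n\|_{H^1}=o(\|u_n'\|^{1/3}),\qquad \int u_n^6\geq(3-o(1))\|u_n'\|^2 .
$$
Hence $\ell_n\|v_n'\|\to\|Q'\|$ and $\limsup\ell_n^2\cH(v_n)\leq0$. Cut $v_n$ at one of its zeros and extend it by zero to a function $\tilde v_n$ on $\R$. By (V), along a subsequence,
$$
V_n=\sigma\ell_n^{1/2}\tilde v_n(x_n+\ell_n\,\cdot)\longrightarrow Q\quad\text{in }H^1(\R).
$$
The support of $V_n$ lies in an interval of length $2\pi/\ell_n$ and $Q>0$, so $\ell_n\to0$. Since $\|u_n-z_n\|^2=\|v_n\|^2+2\pi c_n^2$, we also have $c_n\to0$. With $D_n=(-\pi/\ell_n,\pi/\ell_n)$, we obtain
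$$
\|\sigma\ell_n^{1/2}(u_n-z_n)(x_n+\ell_n\,\cdot)-Q\|_{H^1(D_n)}\leq\sqrt{2\pi}|c_n|+\|V_n-Q\|_{H^1(\R)}+\|V_n\|_{H^1(\R\setminus D_n)}\longrightarrow0 .
$$

Thus, at each time where \eqref{hyp} holds, there are $\sigma,\la,X$ such that
\begin{equation}\label{close}
\la=o(1),\qquad\la\|\partial_xu\|=\|Q'\|+o(1),\qquad\|\ep-\tilde z\|_{H^1(D)}=o(1),
\end{equation}
where $\tilde z=\sigma\la^{1/2}z(X+\la\,\cdot)$. By \eqref{hyp} we have $\la\cH_++\la\|z\|_{H^1}^6=o(1)$, and therefore
\begin{equation}\label{ztilde}
\|\tilde z\|_{L^\infty}+\|\tilde z\|_{L^5(D)}=o(1),\qquad\int_D(\tilde z_y^2+\tilde z^6)=o(\la).
\end{equation}
Two choices of parameters in \eqref{close} have the same sign. Their scales have ratio $1+o(1)$, and their centers differ by $o(\la)$ modulo $2\pi$.

We now adjust the parameters. We have $\la\partial_\la w=\La w$ and $\la\partial_Xw=w_y$. By \eqref{ids} and parity, the corresponding Jacobian matrix of the two quantities in \eqref{orth} is $\|\La Q\|^2\mathrm{Id}+o(1)$, while the quantities themselves are $o(1)$ and their second derivatives are bounded. The implicit function theorem gives a unique pair $(\la,X\bmod2\pi)$ near the previous one for which \eqref{orth} holds, and \eqref{close} is preserved. This pair and $\sigma$ depend continuously on $u(t)\in H^1$. They are $C^1$ in $t$ because $u\in C^1_tH^{-2}_x$. We lift $X$ to $\R$.

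Finally, for $f\in H^1(D)$,
$$
\int_Df^6\leq\|f\|_{L^2(D)}^2\|f\|_{L^\infty(D)}^4\lesssim\|f\|_{L^2(D)}^4\|f'\|_{L^2(D)}^2+\kappa^2\|f\|_{L^2(D)}^6 .
$$
We apply this to $f=\ep-\tilde z$. Together with \eqref{close} and \eqref{ztilde}, it gives \eqref{small} and \eqref{small2}.
\end{proof}

For a bubble we introduce the time $s$ by $ds=\la^{-3}dt$, and we set $\beta=\la_s/\la$ and $\gamma=X_s/\la-1$. Then
\begin{equation}\label{eqw}
w_s+(w_{yy}-w+w^5)_y=\beta\La w+\gamma w_y\qquad\text{on }\R .
\end{equation}
On the circle we extend $\ep$ to a continuous function on $\R$ that is constant on each component of $\R\setminus D$. We measure it in the Hilbert space $\cX$ with norm
$$
\|f\|_\cX^2=\int_\R|f'|^2+\int_\R|f|^2e^{-|y|},\qquad\text{so that}\qquad|f(y)|\lesssim(1+|y|)^{1/2}\|f\|_\cX .
$$
We write $N=\|\ep\|_\cX$ and
$$
\cP=(w_{yy}-w+w^5,\La Q),\qquad B(f)=\int_\R|f'|^2+10\int_\R yQ^3Q'|f|^2 .
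$$

\begin{proposition}\label{est}
A bubble satisfies
\begin{gather}
\|\ep\|_{L^\infty}+N+|\beta|+|\gamma|\lesssim\eta,\qquad\la\|\partial_xu\|=\|Q'\|+O(\eta),\qquad\sigma\int u^5>0,\label{basic}\\
2\la^2\cH=-2(\ep,Q)+\int\ep_y^2-5\int Q^4\ep^2+O(\eta N^2+\eta\kappa),\label{energy}\\
\cP=-2\la^2\cH+B(\ep)+O(\eta N^2+\eta\kappa).\label{P}
\end{gather}
In particular $X$ is increasing, and
\begin{equation}\label{dX}
dX=(1+O(\eta))\la\,ds=(1+O(\eta))\frac{\|\partial_xu\|^2}{\|Q'\|^2}\,dt,\qquad\Big|\frac{d\la}{dX}\Big|\lesssim\eta .
\end{equation}
\end{proposition}

\begin{proof}
The bounds on $\|\ep\|_{L^\infty}$, $N$ and $\la\|\partial_xu\|$ follow from \eqref{small} and the Sobolev inequality on unit intervals. We also have $\int_D|w^5-Q^5|\lesssim\eta$, so $\sigma\la^{3/2}\int u^5=4m+O(\eta)>0$.

The function $w$ is uniformly bounded in $H^1$ on unit intervals. Consequently, in an integral that carries a weight $O(e^{-|y|/2})$, we may replace $w$ by $Q+\ep$, or $\R$ by $D$, at the cost $O(\kappa^2)=O(\eta\kappa)$. We use this repeatedly. For instance,
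\begin{equation}\label{orthep}
|(\ep,\La Q)|+|(\ep,y\La Q)|\lesssim\kappa^2 .
\end{equation}
Pairing \eqref{eqw} with $\La Q$ and $y\La Q$ gives a linear system for $(\beta,\gamma)$. Its matrix is $\|\La Q\|^2\mathrm{Id}+O(\eta)$ and its right-hand side is $O(\eta)$. This proves \eqref{basic} and \eqref{dX}.

Next we expand $2\la^2\cH=\int_Dw_y^2-\frac13\int_Dw^6$. The linear term is $-2(\ep,Q''+Q^5)=-2(\ep,Q)$. The terms of degree $3$, $4$ and $5$ in $\ep$ contain a factor $Q$, so they are $O(\eta N^2)$. The term of degree $6$ is bounded by \eqref{small2}. This gives \eqref{energy}. In the same way,
\begin{align*}
\cP&=-(\ep,\cL\La Q)+10(Q^3\ep^2,\La Q)+O(\eta N^2+\eta\kappa)\\
&=2(\ep,Q)+\int(5Q^4+10yQ^3Q')\ep^2+O(\eta N^2+\eta\kappa).
\end{align*}
Adding \eqref{energy} gives \eqref{P}.
\end{proof}

\section{The functional $\cJ$ and proof of Theorem \ref{laps}}\label{functional}

The next proposition gives a necessary condition for a bubble to cross the support of a weight $a$. We regard $\la$ as a function of $X$.

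\begin{proposition}\label{key}
Let $u$ be a bubble on $[t_1,t_2]$, and set $X_j=X(t_j)$. On the circle, assume that $X_2-X_1\leq4\pi$. Let $a\in C_c^\infty(\R)$ be nonnegative and supported in $[X_1,X_2]$. Define
$$
\Gamma=-a'\quad\text{on the line},\qquad\Gamma=-a'-2\sum_{k\geq1}a'(\cdot+2\pi k)\quad\text{on the circle},
$$
and
$$
\bar\la=\max_{[t_1,t_2]}\la,\qquad Y=\int_{X_1}^{X_2}\la^{1/2}dX,\qquad\cE=\eta\|a'\|_{L^\infty}+\bar\la^{1/2}\|a''\|_{L^2}+\bar\la\|a''\|_{L^\infty}.
$$
Then, with an absolute constant $C$,
\begin{equation}\label{passage}
4m^2\int_{X_1}^{X_2}\la^{1/2}\,\Gamma\,dX\leq2m\sigma\int_\R u(t_1,x)a(x)\,dx+C\bar\la^{3/2}\|a'\|_{L^\infty}+C\cE Y .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{laps}]
The first assertion follows from Propositions~\ref{decomp} and \ref{est}. By \eqref{dX}, and because $4\pi\|Q'\|^2=\sqrt3\pi^2<18$, it remains to prove that $X_2-X_1<4\pi$. Suppose that this fails. We shrink the interval, keeping $t_0$ as an endpoint, so that $X_2-X_1=4\pi$.

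We have $|d\la/dX|\lesssim\eta$ and $\bar\la\leq\eta$. Hence $\la\geq\bar\la/2$ on a subinterval of $[X_1,X_2]$ of length $\gtrsim\bar\la/\eta$, and
\begin{equation}\label{Y}
\bar\la^{3/2}\lesssim\eta Y .
\end{equation}
Let $d=\eta^{-1/2}\bar\la\leq\eta^{1/2}$. Choose $q\in C_c^\infty(X_1,X_1+2\pi)$ with $0\leq q\leq1$, $|q'|\lesssim1/d$, and $q=1$ on $[X_1+d,X_1+2\pi-d]$. Our tent function is
$$
a(x)=\int_{x-2\pi}^xq .
$$
Then $a'=q-q(\cdot-2\pi)$, and the sum defining $\Gamma$ telescopes:
$$
\Gamma=q+q(\cdot-2\pi).
$$
So $\Gamma\geq0$, and $\Gamma=1$ on $[X_1,X_2]$ outside a set of measure at most $4d$. By \eqref{Y},
$$
\int_{X_1}^{X_2}\la^{1/2}\Gamma\,dX\geq Y-4d\bar\la^{1/2}\geq(1-C\eta^{1/2})Y .
$$
Moreover $\|a'\|_{L^\infty}\leq1$ and $\cE\lesssim\eta+(\bar\la/d)^{1/2}+\bar\la/d\lesssim\eta^{1/4}$. By Fubini's theorem and periodicity, $\int_\R u(t_1)a=\cI\int q$. Thus \eqref{passage} and \eqref{Y} give
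$$
4m^2(1-C\eta^{1/4})Y\leq2m\,\sigma\cI\int q .
$$
Since $0<\int q\leq2\pi$, we conclude that
$$
\sigma\cI\gtrsim Y\gtrsim\eta^{-1}\bar\la^{3/2}\gtrsim\eta^{-1}\|\partial_xu(t_0)\|^{-3/2}.
$$
For small $\eta$ this contradicts \eqref{sign}.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
We need the following averaged lower bound for $\cP$. It is proved in the next subsection.

\begin{proposition}\label{average}
Let $u$ be a bubble for $s\in[s_1,s_2]$, and let $\chi$ be a real Lipschitz function with $\chi(s_1)=\chi(s_2)=0$. Then
$$
\int_{s_1}^{s_2}\la^{1/2}\chi^2\,\cP\,ds\geq-C\int_{s_1}^{s_2}\la^{1/2}(\chi_s^2+\eta\kappa\chi^2)\,ds .
$$
\end{proposition}

Let $\zeta(y)=\int_{-\infty}^y\La Q$. The function $\zeta+m$ is odd, and $\zeta$ converges exponentially to $0$ at $-\infty$ and to $-2m$ at $+\infty$. Set $b(s,y)=a(X+\la y)$ and
$$
\cJ=\sigma\int_\R u(t,x)\,a(x)\,\zeta\Big(\frac{x-X}{\la}\Big)dx=\la^{1/2}(w,b\zeta).
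$$
At time $t_1$ we have $b=0$ for $y\leq0$, and at time $t_2$ we have $b=0$ for $y\geq0$. In both cases $|b|\leq\la|y|\|a'\|_{L^\infty}$. Since $w$ is bounded,
\begin{equation}\label{ends}
\cJ(t_2)-\cJ(t_1)=2m\sigma\int_\R u(t_1)a+O(\bar\la^{3/2}\|a'\|_{L^\infty}).
\end{equation}
We differentiate the first expression of $\cJ$ by means of \eqref{gKdV}. At fixed $x$, the $s$-derivative of $y=(x-X)/\la$ is $-(1+\gamma+\beta y)$. Therefore
$$
\la^{-1/2}\cJ_s=\big(w_{yy}-w+w^5-(\gamma+\beta y)w,\;b\La Q\big)+\big(w_{yy}+w^5,\;b_y\zeta\big)=:J_1+J_2 .
$$

{\em The term $J_1$.} If we replace $b$ by $a(X)$, we get exactly $a(X)\cP$, by \eqref{orth}. The function $(b-a(X))\La Q$ and its derivative are $O(\la\|a'\|_{L^\infty}e^{-|y|/2})$. Using $Q''-Q+Q^5=0$ and \eqref{basic}, we obtain
$$
J_1=a(X)\cP+O(\eta\la\|a'\|_{L^\infty}).
$$

{\em The term $J_2$.} We integrate by parts once. On the circle we then split $\R$ into the translates of $D$ by $y_k=2\pi k/\la$. At most four of them meet the support of $b$. On the line there is only the term $k=0$. With $G_k=(b_y\zeta)(\cdot+y_k)$, periodicity gives
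$$
J_2=\sum_k\int_D(-w_yG_k'+w^5G_k),\qquad\|G_k\|_{L^\infty}+\|G_k'\|_{L^2}\lesssim\la\|a'\|_{L^\infty}+\la^{3/2}\|a''\|_{L^2}.
$$
Since $\|\ep_y\|_{L^2}+\int_D|w^5-Q^5|\lesssim\eta$, replacing $w$ by $Q$ costs $O(\la\cE)$. We integrate by parts back and use $Q''+Q^5=Q$; the boundary terms are $O(\kappa^2\|G_k\|_{L^\infty})$. We also have
$$
b_y(y+y_k)=\la a'(X+2\pi k)+O(\la^2|y|\|a''\|_{L^\infty}).
$$
Hence
$$
J_2=\la\sum_ka'(X+2\pi k)\int_DQ\,\zeta(\cdot+y_k)+O(\la\cE).
$$
Up to $O(\kappa^2)$, the last integral equals $0$ for $k<0$, $-4m^2$ for $k=0$, and $-8m^2$ for $k>0$. We have proved that
\begin{equation}\label{Js}
\la^{-1/2}\cJ_s=a(X)\cP+4m^2\la\,\Gamma(X)+O(\la\cE).
\end{equation}

Since $a\geq0$ on $\R$, we have $(a')^2\leq2a\|a''\|_{L^\infty}$. So $\chi=\sqrt{a(X)}$ is Lipschitz, vanishes at both endpoints, and satisfies $\chi_s^2\lesssim\la^2\|a''\|_{L^\infty}\leq\la\cE$. We also have $\eta\kappa\chi^2\lesssim\la\cE$, because $\kappa=0$ on the line and $\|a\|_{L^\infty}\lesssim\|a'\|_{L^\infty}$ on the circle. Proposition~\ref{average} and \eqref{dX} give
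$$
\int\la^{1/2}a(X)\cP\,ds\geq-C\cE Y .
$$
We multiply \eqref{Js} by $\la^{1/2}$, integrate in $s$, and use \eqref{dX} and \eqref{ends}. This yields \eqref{passage}. \qed

\subsection{Proof of Proposition \ref{average}}
We use an inequality that is uniform in the time frequency $\omega$. Its proof is given in the Appendix. Here $H^{-2}(-K,K)$ is the dual of $H_0^2(-K,K)$.

\begin{proposition}\label{spectral}
There is $K\geq1$ such that, for all $\omega\in\R$, all $\beta,\gamma\in\C$ and all complex valued $f\in\cX$,
\begin{multline}\label{spec}
K^{-1}\|f\|_\cX^2\leq B(f)+K\Big(|(f,Q)|^2+|(f,\La Q)|^2+|(f,y\La Q)|^2\\
+\|i\omega f-(\cL f)'-\beta\La Q-\gamma Q'\|_{H^{-2}(-K,K)}^2\Big).
\end{multline}
\end{proposition}

For small $\eta$ we have $(-K,K)\subset D$. On this interval \eqref{eqw} reads
$$
\ep_s-(\cL\ep)_y-\beta\La Q-\gamma Q'=\beta\La\ep+\gamma\ep_y-\big((Q+\ep)^5-Q^5-5Q^4\ep\big)_y .
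$$
By \eqref{basic}, the right-hand side is $O(\eta N)$ in $H^{-2}(-K,K)$. Let $\theta=\la^{1/4}\chi$ and $f=\theta\ep$, extended by zero outside $[s_1,s_2]$. Then $f\in L^2(\R_s;\cX)$. Since $\theta$ vanishes at the endpoints and $\theta_s=\frac14\beta\theta+\la^{1/4}\chi_s$, we have on $\R\times(-K,K)$
$$
f_s-(\cL f)_y-\theta\beta\La Q-\theta\gamma Q'=r,\qquad\|r\|_{H^{-2}(-K,K)}\lesssim\eta|\theta|N+\la^{1/4}|\chi_s| .
$$
Next, $|(\ep,Q)|\lesssim\eta$, and $|(\ep,Q)|\lesssim\la^2|\cH|+N^2+\kappa$ by \eqref{energy}. Together with \eqref{orthep}, this gives
$$
(\ep,Q)^2+(\ep,\La Q)^2+(\ep,y\La Q)^2\lesssim\eta(\la^2|\cH|+N^2+\kappa).
$$

We take the Fourier transform in $s$, apply \eqref{spec} to $\hat f(\omega)$, $\widehat{\theta\beta}(\omega)$, $\widehat{\theta\gamma}(\omega)$, and integrate in $\omega$. As $B$ is a bounded Hermitian form on $\cX$, Plancherel's theorem gives
$$
K^{-1}\int\theta^2N^2ds\leq\int\theta^2B(\ep)\,ds+C\eta\int\theta^2(\la^2|\cH|+N^2+\kappa)\,ds+C\int\la^{1/2}\chi_s^2\,ds .
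$$
By \eqref{P}, it follows that
$$
\int\theta^2\cP\,ds\geq\int\theta^2\Big((K^{-1}-C\eta)N^2-\la^2(2\cH+C\eta|\cH|)-C\eta\kappa\Big)ds-C\int\la^{1/2}\chi_s^2\,ds .
$$
For small $\eta$ the coefficient of $N^2$ is positive, and $\la^2(2\cH+C\eta|\cH|)\leq3\la^2\cH_+\leq3\eta\kappa$ by \eqref{small2}. The proposition follows. \qed

\section{Proof of Theorem \ref{threshold}}\label{secthreshold}

\subsection{Proof of (i)}
Let $v=u-\cI/(2\pi)$, so that $\|v\|^2=\cM-\cI^2/(2\pi)$. For every $\alpha>0$, inequality \eqref{GN} gives
$$
\frac13\int u^6\leq\frac{1+\alpha}3\int v^6+C_\alpha\cI^6\leq(1+\alpha)\frac{\|v\|^4}{\|Q\|^4}\|\partial_xu\|^2+C_\alpha\cI^6 .
$$
If $\|v\|<\|Q\|$, we take $\alpha$ small, and the conservation of $\cH$ bounds $\|\partial_xu\|$.

The only remaining case is $\cM=\|Q\|^2$ and $\cI=0$. We claim that $\|\partial_xu(t)\|\leq\max(1,\cH_+/\delta)$ for all $t$. If this fails at some time, then \eqref{hyp} holds with $z=0$ near that time. So $u$ is a bubble there, and $n:=\|\ep\|_{H^1(D)}\leq\eta$. Note that $N\lesssim n$. The mass constraint reads
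$$
2(\ep,Q)+\int_D\ep^2=O(\la^2).
$$
Combining it with \eqref{energy} and \eqref{small2}, we get
\begin{equation}\label{upper}
\int_D(\ep_y^2+\ep^2-5Q^4\ep^2)\leq C\eta(n^2+\la),\qquad|(\ep,Q)|\lesssim n^2+\la^2 .
\end{equation}
Let $\psi(y)=\psi_0(\la y)$, where $\psi_0\in C_c^\infty(-\pi,\pi)$, $0\leq\psi_0\leq1$ and $\psi_0=1$ on $[-1,1]$. We apply (C) to $\psi\ep$. By \eqref{orthep}, \eqref{upper} and $|\psi'|\lesssim\eta$,
$$
\int_D\psi^2(\ep_y^2+\ep^2)-5\int_DQ^4\ep^2\geq c\int_D\psi^2(\ep_y^2+\ep^2)-C\eta(n^2+\la).
$$
We add $\int_D(1-\psi^2)(\ep_y^2+\ep^2)$ to both sides and compare with \eqref{upper}. This gives $n^2\lesssim\eta\la$. Hence $\int_D|\ep|\leq(2\pi/\la)^{1/2}n\lesssim\eta^{1/2}$, and
$$
0=\sigma\la^{-1/2}\cI=\int_D(Q+\ep)=4m+O(\eta^{1/2}).
$$
This is a contradiction, and the claim is proved.

\subsection{Proof of (ii)}
By the symmetry $u\mapsto-u$ we may assume $I\leq0$. Choose $g$ as in \eqref{g} with
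$$
\int g^5>0,\qquad\|g\|^2<\min\Big(\|Q\|^2+\frac\delta2,\ M-\frac{I^2}{2\pi}\Big).
$$
Choose $z\in C^\infty(\T)$, constant near $0$, with $\int z=I$ and $\|z\|^2=M-\|g\|^2$. For small $\ell$ we have $\int zg_\ell=0$, so $\varphi=z+g_\ell$ satisfies $\cI(\varphi)=I$ and $\cM(\varphi)=M$. As $\ell\to0$, we have $\ell^2\cH(\varphi)\to\cH(g)<0$ and $\ell^{3/2}\int\varphi^5\to\int g^5>0$.

Let $u$ be a solution whose datum is close enough to $\varphi$ in $H^1$, depending on $\ell$. Then
$$
\|u(0)-z\|^2<\|Q\|^2+\frac\delta2,\qquad\int u(0)^5>0,\qquad\cI\leq\|\partial_xu(0)\|^{-3/2}.
$$
Since $-\cH\leq\frac16\int u^6\leq C_M(1+\|\partial_xu\|^2)$, we also have $\|\partial_xu(t)\|\geq G_\ell$ on the whole lifespan, where $G_\ell\to\infty$ as $\ell\to0$.

Let $[0,t^*)\subset[0,T_+)$ be the largest interval on which $\|u(t)-z\|^2<\|Q\|^2+\delta$. For small $\ell$, \eqref{hyp} holds on this interval, $\sigma=1$, and \eqref{sign} holds with $t_0=0$. Theorem~\ref{laps} gives $\int_0^{t^*}\|\partial_xu\|^2dt\leq18$. On the other hand,
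$$
\Big|\frac d{dt}\|u-z\|^2\Big|=2\Big|\int(uz'''+u^5z')\Big|\leq C_{z,M}\|\partial_xu\|^{3/2}\leq C_{z,M}G_\ell^{-1/2}\|\partial_xu\|^2 .
$$
For small $\ell$, the quantity $\|u-z\|^2$ therefore varies by less than $\delta/4$ on $[0,t^*)$. Hence $t^*=T_+$ and $T_+\leq18G_\ell^{-2}$. The center travels a distance at most $4\pi$ on $[0,T_+)$, so it converges. \qed

\section{Proof of Theorem \ref{line}}\label{secline}

Let $\mathcal O$ be the interior of the set of data in $\mathcal U$ that satisfy the conclusion. We must show that $\mathcal O$ meets every small open ball $\mathcal V\subset\mathcal U$. Let $\varphi$ be the center of $\mathcal V$. By Proposition~\ref{decomp} we may assume that, on $\mathcal V$, the sign $\sigma$ is constant, and that $|X(0)|\leq R_0$ and $\cH\leq-R_0^{-2}$ for some $R_0\geq1$. By \eqref{energy} we have $\la^2|\cH|\lesssim\eta$. So $\la(t)\leq R_0$ for all $t$ and all data in $\mathcal V$.

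Fix a nonnegative $a_1\in C_c^\infty(1,2)$ with $\|a_1\|=1$, and set $a_R=a_1(\cdot/R)$ for $R\geq R_0$. Let $\psi\in\mathcal V$, and suppose that the center of the corresponding solution reaches $2R$ at a time $t_2<T_+$. We apply Proposition~\ref{key} with $t_1=0$ and $a=a_R$. Here
$$
\|a_R'\|_{L^\infty}+\cE\lesssim R^{-1},\qquad Y\leq3RR_0^{1/2},\qquad\bar\la\leq R_0 .
$$
Hence $\sigma(\psi,a_R)\geq-C_1R_0^{1/2}$, with a constant $C_1$ independent of $R$ and $\psi$.

Consequently, for data in the open set
$$
\mathcal V_R=\{\psi\in\mathcal V:\ \sigma(\psi,a_R)<-C_1R_0^{1/2}\},
$$
the center stays below $2R$ and so converges. By \eqref{dX}, $\int_0^{T_+}\|\partial_xu\|^2dt<\infty$. Since $\|\partial_xu\|\gtrsim R_0^{-1}$, we get $T_+<\infty$. Thus $\mathcal V_R\subset\mathcal O$.

It remains to show that some $\mathcal V_R$ is not empty. The functions $R^{-1/2}a_R$ are bounded in $H^1$ and tend weakly to zero in $L^2$. For a small fixed $\alpha>0$, the function $\psi=\varphi-\sigma\alpha R^{-1/2}a_R$ belongs to $\mathcal V$, and
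$$
\sigma(\psi,a_R)=-(\alpha+o(1))R^{1/2}\qquad\text{as }R\to\infty .
$$
So $\psi\in\mathcal V_R$ for large $R$. \qed

\section{Appendix}

We prove Proposition~\ref{spectral}. We write $\tau=\tanh(2y)$, so that $Q'=-\tau Q$.

\subsection{Reduction to two lemmas}
The first lemma concerns the frequency $\omega=0$. Up to a multiple of $Q'$, the function $A$ below is the odd profile $A_1$ of Martel--Pilod \cite{MP1}. What we need is the sign of $B(A)$.

\begin{lemma}\label{resonance}
There is a smooth, bounded, odd function $A\in\cX$ such that $(\cL A)'=\La Q$, $(A,y\La Q)=0$ and $B(A)\geq m^2$.
\end{lemma}

The second lemma excludes embedded eigenvalues (compare \cite{PW}). We deduce it from a virial identity of Martel \cite{Ma}.

\begin{lemma}\label{noeig}
If $\omega\in\R\setminus\{0\}$ and $g\in\cX$ solves $(\cL g)'=i\omega g$, then $g=0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{spectral}]
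Suppose that \eqref{spec} fails for each $K=n$, with data $\omega_n,\beta_n,\gamma_n,f_n$ and $\|f_n\|_\cX=1$. Since $B(f_n)$ is bounded below, the four terms in parentheses tend to zero. Also $\limsup B(f_n)\leq0$.

Along a subsequence, $f_n\to f$ weakly in $\cX$ and locally uniformly. Since $|f_n|\lesssim(1+|y|)^{1/2}$, integrals of $f_n$ and $|f_n|^2$ against exponentially decaying weights converge. Hence
\begin{equation}\label{limit}
B(f)\leq0,\qquad(f,Q)=(f,\La Q)=(f,y\La Q)=0 .
\end{equation}
Moreover $f\neq0$, since otherwise $B(f_n)\to1$. By \eqref{ids} and \eqref{limit}, the functions $f$, $\La Q$ and $Q'$ are linearly independent.

The sequence $(\omega_n,\beta_n,\gamma_n)$ is bounded. Otherwise we divide the relation
$$
i\omega_nf_n-(\cL f_n)'-\beta_n\La Q-\gamma_nQ'\longrightarrow0
$$
by the norm of this triple. The limit in distributions along a subsequence is then a nontrivial linear relation between $f$, $\La Q$ and $Q'$. So we may pass to the limit and obtain
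$$
i\omega f=(\cL f)'+\beta\La Q+\gamma Q'\qquad\text{on }\R .
$$

{\em First case: $\omega\neq0$.} Choose $c_1,c_2$ with $i\omega c_1=-\beta$ and $i\omega c_2=-\gamma-2c_1$. By \eqref{ids}, $g=f+c_1\La Q+c_2Q'$ solves $(\cL g)'=i\omega g$. Lemma~\ref{noeig} gives $g=0$, which contradicts linear independence.

{\em Second case: $\omega=0$.} Let $g=f+\beta A-\frac\gamma2\La Q$. Then $\cL g$ is a constant $k$, and $(g,Q)=0$. Pairing $\cL g=k$ with $\La Q$ gives $-2mk=-2(g,Q)=0$. So $\cL g=0$. The solutions of this equation that are not multiples of $Q'$ grow exponentially, so $g$ is a multiple of $Q'$. Pairing with $y\La Q$ shows that $g=0$, and pairing with $\La Q$ then shows that $\gamma=0$. Thus $f=-\beta A$ with $\beta\neq0$. By Lemma~\ref{resonance}, $B(f)>0$, which contradicts \eqref{limit}.
\end{proof}

\subsection{Proof of Lemma \ref{resonance}}
Set
$$
\rho(y)=\int_0^y\La Q,\qquad F(y)=\frac12yQ(y)-\rho(y)=-\frac12\int_0^yxQ'(x)\,dx .
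$$
Both functions are odd, $F=O(y^3)$ at the origin, and $F(+\infty)=-\rho(+\infty)=m$. Since $(\frac12yQ^2)'=Q\La Q$, we have $(QF)'=-\rho Q'$. Define
$$
A=hQ',\qquad h(y)=h_0+\int_0^y\frac{F}{\tau^2Q}.
$$
The function $h$ is smooth and even, and $(Q')^2h'=QF$. Therefore
$$
Q'\cL A=-\big((Q')^2h'\big)'=\rho Q',\qquad\text{that is,}\qquad\cL A=\rho .
$$
As $y\to+\infty$ we have $F=m+O(ye^{-y})$. Since $(1/Q)'=\tau/Q$, this gives $h=m/Q+O(y^2)$. It follows that $A+m$ and $A'=-F/\tau+hQ(1-Q^4)$ are $O(y^2e^{-y})$. So $A$ is bounded and belongs to $\cX$. By \eqref{ids} we can choose $h_0$ so that $(A,y\La Q)=0$.

In the rest of this proof, integrals are over $(0,\infty)$ unless stated otherwise. We multiply $\cL A=\rho$ by $yA'$ and by $A$, and integrate by parts:
\begin{align*}
\int y\rho A'&=\frac12\int(A')^2-\frac12\int(A^2-m^2)+\frac52\int Q^4A^2+10\int yQ^3Q'A^2,\\
\int(\rho A-m^2)&=\int(A')^2+\int(A^2-m^2)-5\int Q^4A^2 .
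\end{align*}
The first right-hand side plus half of the second equals $\frac12B(A)$. By the choice of $h_0$ we have $\int y\rho'A=0$, so
$$
\int y\rho A'=\int y(\rho A-m^2)'=-\int(\rho A-m^2).
$$
Hence $B(A)=\int(m^2-\rho A)$. Now $\rho A=-h(QF)'$ and $hQF\to m^2$ at $+\infty$. As $R\to\infty$, this gives
$$
\int_0^R\rho A=-m^2+\int_0^R\frac{F^2}{\tau^2}+o(1).
$$
We arrive at the formula
$$
B(A)=m^2+\int_0^\infty\Big(m^2-\frac{F^2}{\tau^2}\Big)dy .
$$
Finally, regard $F$ as a function of $\tau\in[0,1]$. Its derivative
$$
\frac{dF}{d\tau}=\frac{3^{1/4}}4\,y\tanh(2y)\cosh^{3/2}(2y)
$$
is nonnegative and increasing. So $F$ is convex in $\tau$, and it equals $0$ at $\tau=0$ and $m$ at $\tau=1$. Thus $0\leq F\leq m\tau$, and $B(A)\geq m^2$. \qed

\subsection{Proof of Lemma \ref{noeig}}
The function $g$ is smooth and solves $-g'''+g'-i\omega g=5(Q^4g)'$. The constant coefficient equation has the solutions $e^{iky}$ with $k^3+k=\omega$. One root $k$ is real and nonzero, and the other two are complex conjugate and not real.

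The perturbation has integrable coefficients. By Levinson's theorem \cite[Chapter~3, Theorem~8.1]{CL}, near each of $\pm\infty$ there is a basis of solutions that are asymptotic to these three exponentials, together with their first two derivatives. Since $g'\in L^2$, only the decaying solution can occur at each end. Hence $g$ and all its derivatives decay exponentially.

Let $v=\cL g$. Then $v'=i\omega g$ and $\cL v'=i\omega v$. Put $S=1-\tau^2$, so that $Q^4=3S$, $\tau'=2S$ and $S'=-4\tau S$. We multiply the equation for $v$ by $\tau\bar v$, take real parts and integrate by parts:
\begin{align*}
0=\operatorname{Re}\int_\R(\cL v')\,\tau\bar v&=-\frac32\int_\R\tau'|v'|^2+\frac12\int_\R\big(\tau'''-\tau'+5(Q^4\tau)'\big)|v|^2\\
&=-3\int_\R\big(S|v'|^2+(5S-7S^2)|v|^2\big)=-3\int_\R SQ^2\Big|\Big(\frac vQ\Big)'\Big|^2 .
\end{align*}
The last equality uses $(SQ')'=(5S-7S^2)Q$. So $v$ is a multiple of $Q$. Then $i\omega v=\cL v'=0$, which gives $v=0$ and $g=0$. \qed

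\end{document}
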